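\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[centering,includehead,width=14cm,height=22.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\Crs}{\mathcal{C}_{(r,s)}}
\newcommand{\Rrs}{R_{(r,s)}}
\newcommand{\Ers}{E_{(r,s)}}
\newcommand{\Wrs}{W_{(r,s)}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ft}{ft}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Real rational curves through conjugate points}
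\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound from above the number of real curves among the $N_d$ rational plane curves of degree $d$ through $r$ real points and $s$ pairs of conjugate points. The bounds hold on average over very small neighborhoods of every configuration. We show that a single conjugate pair forces the proportion of real curves to tend to zero, so that a chamber on which all solutions are real, if there is one, has inradius at most $2e^{-c\sqrt d}$. Furthermore, we show that the average over a neighborhood of radius $\varepsilon$ is at most $(r+s)!\,(C\log(d/\varepsilon))^{18d}$. A construction modeled on a broccoli curve shows that the factorial is optimal, and that the expected number of real curves through random points is $d^{\,r+s+o(d)}$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

In \cite{Wel05} Welschinger defined a signed count $\Wrs$ of the real rational plane curves of degree $d$ through $r$ real points and $s$ pairs of conjugate points, where $r+2s=3d-1$, and proved that it does not depend on the configuration $\calP$. The actual number $\Rrs(\calP)$ of these curves does depend on $\calP$. It satisfies
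$$|\Wrs|\le \Rrs(\calP)\le N_d,$$
where $N_d$ is Kontsevich's number of complex solutions. Both ends of this inequality can be computed tropically \cite{Mik05,Shu06}. In particular, $\Wrs$ is a \textit{broccoli invariant} \cite{GMS13}, and it is the value at $y=-1$ of a \textit{refined broccoli invariant} of G\"ottsche and Schroeter \cite{GS16}.

Much less is known about the number in the middle, for whose sake these invariants were introduced. Fulton asked how many solutions of an enumerative problem can be real, and the problem is called \textit{maximal} if all of them can; see the survey \cite{Sot03}. For $s=0$ Itenberg, Kharlamov and Shustin \cite{IKS04} showed that the logarithms of both bounds are asymptotic to $3d\log d$, and this determines the growth of $\log R_{(r,0)}$. Itenberg and Mikhalkin \cite{IM13} showed that in large degree some solutions are non-real if the points are real and close to the tropical limit. Away from such limits a signed count gives no upper bound. For configurations with conjugate pairs, the ones counted by broccoli curves, this leaves open both the order of growth of $\Rrs$ and the question of maximality.

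In this paper we address both questions for the \textit{smoothed count} $\Rrs(\calP,\varepsilon)$ (Definition \ref{def-smoothed}). This is the mean number of real curves when each point of an arbitrary configuration $\calP$ is moved at random by at most $\varepsilon$, as in the smoothed analysis of \cite{ST04}. Our estimates depend on $\varepsilon$ only through $\log(1/\varepsilon)$. Hence they also apply on chambers which are far too small to affect an average over all configurations. First we prove (Theorem \ref{thm-upper})
$$\Rrs(\calP,\varepsilon)\le (r+s)!\,\big(C\log(d/\varepsilon)\big)^{18d}$$
with an absolute constant $C$. In comparison, $N_d=(r+2s)!\,e^{O(d)}$. So a conjugate pair contributes like two points to the complex count, but only like one point to the real count. The factor $(r+s)!$ cannot be improved (Theorem \ref{thm-lower}), and the expected number $\Ers$ of real curves through random points satisfies (Corollary \ref{cor-law})
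$$\log \Ers=(r+s)\log d+O(d\log\log d).$$
For $r\le1$ this is a square root law, like those known for random polynomial systems \cite{SS93} and for lines on random hypersurfaces \cite{BLLP19}.

The first bound is useful only when there are many pairs. By a different argument we show that one pair already makes almost all solutions non-real. For every $\theta>0$ and all $s\ge1$ we have (Theorem \ref{thm-onepair})
$$\frac{\Rrs(\calP,\varepsilon)}{N_d}\le\theta+C_\theta\,\frac{\log(2/\varepsilon)}{\sqrt d}.$$
In particular, if $s\geq1$, then the solutions cannot all be real throughout a neighborhood of radius larger than $2e^{-c\sqrt d}$ of any configuration (Corollary \ref{cor-thin}).

Replacing an analytic system by a polynomial one of logarithmic degree is an idea from the work of Yomdin, see \cite{YC04}. It also underlies the coarse B\'ezout theorem of \cite{BPPSS}. Here the number of variables grows with $d$ and the curves may be arbitrarily close to reducible ones, so we combine it with the splitting into near and far terms of the fast multipole method \cite{GR87}. The second bound rests on the observation that cross-ratios of marked points have small degree as functions of the point conditions. This follows from the asymptotics of $N_d$ predicted in \cite{DI95} and proved by Tian and Wei \cite{TW}.

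We do not prove that the problem is non-maximal: chambers below the stated size are not excluded, and for $s=0$ our upper bounds give nothing new. These limitations are discussed at the end of Section \ref{sec-onepair}.

\section{Preliminaries and notation}\label{sec-pre}

Throughout, $d\ge3$ and $n=3d-1=r+2s$. The letters $C$ and $c$ denote positive constants which may change from line to line. They are absolute unless a subscript indicates otherwise.

\subsection{Complex curves through points}\label{sub-complex}
We refer to \cite{FP97} for the following. There is a dense Zariski open set $U\subset(\PP^2)^n$, invariant under permutations and conjugation, over which
$$\ev:\Mbar_{0,n}(\PP^2,d)\to(\PP^2)^n$$
is an unramified covering of degree $N_d$. We may choose $U$ such that each fiber consists of maps $f:(\PP^1;t_1,\ldots,t_n)\to\PP^2$ which are birational onto $N_d$ distinct curves, smooth at the points $f(t_i)$. We call the $t_i$ the \textit{markings}.

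\begin{theorem}[Growth of Kontsevich numbers, {\cite[Theorem 1.1]{TW}}]\label{thm-TW}
There are $x_0\in\RR$ and $a>0$ such that $N_d/(3d-1)!=e^{-dx_0}d^{-7/2}\big(a+O(1/d)\big)$.
\end{theorem}

All $N_d$ are positive. Hence $N_d\,e^{dx_0}d^{7/2}/(3d-1)!$ lies between two positive constants in all degrees, including $1$ and $2$.

\subsection{Real configurations and smoothed counts}\label{sub-real}
Let $\Crs=(\RR\PP^2)^r\times(\CC\PP^2)^s$. This is a manifold of dimension $2n$. We embed it into $(\PP^2)^n$ by adjoining the conjugates of the last $s$ points. Its image is Zariski dense, so almost every $\calP\in\Crs$ lies in $U$. Such a $\calP$ is \textit{in general position}, and $\Rrs(\calP)$ denotes the number of real curves among the $N_d$ solutions.

For a real solution, conjugation lifts to an antiholomorphic involution of the domain, which fixes the $r$ real markings and exchanges the markings of each pair. This involution has a fixed point: if $r=0$, then $d$ is odd, and we can intersect the curve with a real line. So it is $t\mapsto\bar t$ in a suitable coordinate.

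We give $\CC\PP^2$ the Fubini--Study metric of diameter $\pi/2$, and $\RR\PP^2$ the induced metric. Means are taken with respect to the Riemannian volumes.

\begin{definition}[Smoothed and expected counts]\label{def-smoothed}
Let $\calP\in\Crs$ be arbitrary and $0<\varepsilon\le1$. The \textit{box} $B(\calP,\varepsilon)\subset\Crs$ is the product of the balls of radius $\varepsilon$ around the $r+s$ points of $\calP$. The \textit{smoothed count} $\Rrs(\calP,\varepsilon)$ is the mean of $\Rrs$ over this box. The \textit{expected count} $\Ers$ is the mean of $\Rrs$ over $\Crs$.
\end{definition}

All boxes of a given radius have the same volume. Therefore $\Ers$ is also the mean of $\calP\mapsto\Rrs(\calP,\varepsilon)$.

\section{Real rational curves and their count}\label{sec-count}

\subsection{Partial fractions with small residues}\label{sub-frames}
We first choose affine coordinates in which the residue at each pole of a curve is controlled by the distance to the other poles and to the markings.

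\begin{definition}[Frames and special points]
A \textit{frame} is a system of affine coordinates
$$(X,Y)=\frac{(x_1,x_2)}{x_0-\gamma x_1},$$
where $x_0,x_1,x_2$ are orthonormal coordinates on $\RR^3$ and $\gamma\in\{2,4,\ldots,10d\}$. The \textit{special points} of a marked curve $f$ in this frame are its markings and the poles of $(X,Y)\circ f$.
\end{definition}

\begin{lemma}[Adapted frames]\label{lem-frame}
There is a set of at most $Cd^3$ frames, depending only on $d$, such that every real solution $f$ has the following properties in one of them.
\begin{itemize}
\item[(a)] The map $(X,Y)\circ f$ has $d$ simple poles $a_1,\ldots,a_d$, none of which is a marking.
\item[(b)] In any coordinate on $\PP^1$ in which $\infty$ is a special point, the residue $A_j\in\CC^2$ at a finite pole $a_j$ satisfies $\|A_j\|\le Cd^2|a_j-z|$ for every other finite special point $z$.
\end{itemize}
\end{lemma}

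\begin{proof}
Fix a set of at most $Cd^2$ points of the unit sphere $S^2\subset\RR^3$ which comes within $1/(8d)$ of every point of $S^2$. For each of them fix orthonormal coordinates in which it is $(0,0,1)$. Together with the choices of $\gamma$ this defines our set of frames.

Let $F$ be a real form of degree $d$ defining the curve, and let $|F|$ attain its maximum on $S^2$ at $v$. By Banach's theorem \cite{Ban38}, a symmetric multilinear form on a Euclidean space attains its norm on the diagonal. Applying this to the polarization of $F$, and splitting $h\in\CC^3$ into real and imaginary parts, we get
$$|F(v+h)-F(v)|\le\big((1+2\|h\|)^d-1\big)|F(v)|<|F(v)|\qquad\text{for }\|h\|\le\tfrac1{4d}.$$
So in one of our coordinate systems $F$ has no complex zero within $1/(8d)$ of $(0,0,1)$. This gives $|x_2|\le8d\,\|(x_0,x_1)\|$ on the curve. In particular $g=(x_0/x_1)\circ f$ has degree $d$.

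The critical values of $g$ and its values at the markings are at most $5d-3$ points. Hence, for one of the $5d$ choices of $\gamma$, the open unit disc around $\gamma$ contains none of them. Since $X\circ f=1/(g-\gamma)$, this proves (a).

Let $\phi$ be the branch of $g^{-1}$ on this disc with $\phi(\gamma)=a_j\ne\infty$. It is univalent and omits all other special points, including $\infty$. By Koebe's one-quarter theorem, $|\phi'(\gamma)|\le4|a_j-z|$. Now $\phi'(\gamma)$ is the residue of $X\circ f$ at $a_j$. The residue of $Y\circ f$ is obtained by multiplying it by the value of $x_2/x_1$ at $f(a_j)$, whose modulus is at most $8d\sqrt{1+\gamma^2}$. This proves (b).
\end{proof}

\subsection{Rings and approximate equations}\label{sub-rings}
A \textit{ring} with center $w$ is a set $\{\rho_-\le|t-w|\le\rho_+\}\subset\CC$ with $0\le\rho_-\le\rho_+$ and $\rho_+>0$. Closed discs are rings with $\rho_-=0$. The \textit{enlargement} of the ring is $\{\rho_-/4\le|t-w|\le4\rho_+\}$. The next lemma uses two standard devices of computational geometry, random sampling \cite{HW87} and nested nets.

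\begin{lemma}[Covering by few rings]\label{lem-rings}
Let $m\ge2$ and $1/m\le p\le1$. Every nonempty set $Z\subset\CC$ of at most $m$ points can be covered by at most $Cpm$ rings with centers in $Z$, such that each enlargement contains at most $Cp^{-1}\log m$ points of $Z$.
\end{lemma}

\begin{proof}
Rings are defined by two quadratic inequalities in four parameters, so they cut out at most $m^{C}$ different subsets of $Z$. Select each point of $Z$ independently with probability $p$. A given subset with more than $C'p^{-1}\log m$ elements is missed with probability at most $m^{-C'}$, and with probability at least $1/2$ we select at most $2pm$ points. Taking $C'$ large and adding a point if necessary, we obtain a nonempty $\Sigma\subset Z$ with $|\Sigma|\le3pm$ which meets every ring containing more than $C'p^{-1}\log m$ points of $Z$.

We cover each point of $\Sigma$ by a very small disc. It remains to cover $Z\setminus\Sigma$ by $C|\Sigma|$ rings whose enlargements miss $\Sigma$. For $t\in Z\setminus\Sigma$ let $\tau$ be a nearest point of $\Sigma$ and put $\delta=|t-\tau|$. We call $t$ \textit{thick} if some $\sigma\in\Sigma$ satisfies $\delta/10\le|\sigma-\tau|\le10\delta$, and \textit{thin} otherwise.

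(1) For thin $t$, the set $S=\{\sigma\in\Sigma:|\sigma-\tau|<\delta/10\}$ has diameter smaller than its distance to $\Sigma\setminus S$. Two sets with this property are nested or disjoint, so there are at most $2|\Sigma|$ of them. For each $S$ that occurs, choose $w\in S$ and take the smallest ring with center $w$ which contains all thin points belonging to $S$. Each such point satisfies $\delta\le|t-w|\le1.1\,\delta$. Hence $S$ lies within $|t-w|/5$ of $w$, and $\Sigma\setminus S$ is at distance more than $9|t-w|$ from $w$. So the enlargement misses $\Sigma$.

(2) Define sets $\Sigma_j$ for $j\in\ZZ$ by putting $\Sigma_j=\Sigma$ for $j\ll0$ and letting $\Sigma_j$ be a maximal subset of $\Sigma_{j-1}$ with mutual distances at least $2^j$. Every point of $\Sigma$ is within $2^{j+1}$ of $\Sigma_j$. For thick $t$ choose $j$ with $2^j\le\delta/100<2^{j+1}$. Then $\tau$ and $\sigma$ are within $\delta/50$ of two distinct points of $\Sigma_j$, whose distance is less than $2^{j+12}$. One of these two points, say $\omega$, does not belong to $\Sigma_{j+12}$. Put $\rho_\omega=2^{j'}$, where $j'$ is the largest index with $\omega\in\Sigma_{j'}$. Then
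$$\delta/200\le\rho_\omega\le21\delta\qquad\text{and}\qquad|t-\omega|\le12\delta.$$
So the thick points assigned to a given $\omega$ lie in a disc of radius $2400\rho_\omega$, and their distance to $\Sigma$ is at least $\rho_\omega/21$. They can be covered by a bounded number of discs of radius $\rho_\omega/100$ centered at such points. The enlargements of these discs miss $\Sigma$.
\end{proof}

We say that a rational function has degree at most $K$ if it is given as a quotient of two polynomials of degree at most $K$.

\begin{lemma}[B\'ezout bound with small errors]\label{lem-bezout}
Let $G=(G_1,\ldots,G_q)$ be a real rational map on $\RR^q$ of the form
$$G_i(\xi)=G_i^0\big(\xi,b_1(\xi),\ldots,b_J(\xi)\big)+e_i(\xi).$$
Here the $G_i^0$ are rational functions of degree at most $K\ge1$ on $\RR^{q+J}$, and the $b_j$ and $e_i$ are rational functions of degree at most $H\ge1$ on $\RR^q$. Let $\Omega\subset\RR^q$ be a measurable set on which no denominator vanishes and $|e_i|\le h/H$ for all $i$. If $G(\Omega)$ lies in a coordinate cube of side $h$, then
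$$\int_\Omega|\det dG|\le(5Kh)^q(H+1)^J.$$
\end{lemma}

\begin{proof}
For $S\subset\{1,\ldots,q\}$ let $G^S$ be the map with components $e_i$ for $i\in S$ and $G_i-e_i$ for $i\notin S$. By multilinearity, $\det dG=\sum_S\det dG^S$. The set $G^S(\Omega)$ has volume at most $(2h/H)^{|S|}(3h)^{q-|S|}$.

Treat the $b_j$ as additional unknowns, add their $J$ defining equations, and clear denominators. A point of $\Omega$ in a given fiber of $G^S$ at which $\det dG^S\neq0$ yields an isolated complex solution of the resulting system. By B\'ezout's inequality there are at most $H^{|S|}K^{q-|S|}(H+1)^J$ such points. The area formula now gives
$$\int_\Omega|\det dG^S|\le(2h)^{|S|}(3Kh)^{q-|S|}(H+1)^J,$$
and we sum over $S$.
\end{proof}

\subsection{The upper bound}\label{sub-upper}
The condition that a partial fraction passes through a point has degree about $d$, because it involves all poles. We lower this degree by keeping only the poles near the marking. The effect of the others is recorded in a few Laurent coefficients, which are shared by all markings in a ring. The factor $(r+s)!$ will count the ways to distribute the markings among the rings.

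\begin{theorem}[Upper bound for smoothed counts]\label{thm-upper}
For all $\calP\in\Crs$ and $0<\varepsilon\le1$ we have
$$\Rrs(\calP,\varepsilon)\le(r+s)!\,\big(C\log(d/\varepsilon)\big)^{18d}.$$
\end{theorem}

\begin{proof}
Put $L=\log(d/\varepsilon)\ge1$. If $s=0$ or $L>\sqrt d$, the claim follows from $N_d\le C^dn!$. So assume $s\ge1$ and $L\le\sqrt d$, and put
$$m=n+d=4d-1,\qquad p=L^{-2},\qquad h=\frac{\varepsilon}{C_1d^2},\qquad D=\lceil C_2L\rceil.$$
The constant $C_1$ is fixed in step (5), and $C_2$ is then fixed in step (3). There are at most $Cd^3$ frames in Lemma \ref{lem-frame}. Hence we may fix one of them and count only the real solutions which satisfy (a) and (b) in this frame. We write $f$ for $(X,Y)\circ f$.

(1) \textit{Parameters.} Choose a real coordinate $t$ on the domain as follows. Put $t_1=\infty$ if $r\ge1$. If $r=0$, then $d$ is odd, and we put a real pole at $\infty$. Use the remaining real affine transformations to put $t_{r+1}=\ii$. Then
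\begin{equation}\label{eq-pf}
f(t)=A_0+A_\infty t+\sum_{a_j\ne\infty}\frac{A_j}{t-a_j},
\end{equation}
where the term $A_\infty t$ is present only if $r=0$. Once the real poles and the poles in the upper half-plane are numbered, the marked curve is described by a vector $\xi$ of $(m-3)+2(d+1)=2n$ real parameters. These are the positions of the special points and the coefficients in \eqref{eq-pf}. For a given number of real poles, the map
$$G(\xi)=\big(f(t_1),\ldots,f(t_{r+s})\big)\in(\RR^2)^r\times(\CC^2)^s=\RR^{2n}$$
is rational.

We use a particular numbering of the poles. A \textit{tile} of side $2^j$ is a half-open dyadic square of this side in the open upper half-plane, the mirror image of such a square, or a half-open dyadic interval of this length in $\RR$. The tiles of a given side partition $\CC$, and any two tiles are nested or disjoint. So we can number the finite real poles, and separately the upper poles, such that the poles in each tile have consecutive numbers. A lower pole gets the number of its conjugate.

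(2) \textit{Types.} Apply Lemma \ref{lem-rings} to the finite special points. Assign each finite marking among $t_1,\ldots,t_{r+s}$ to a ring which contains it.

Consider a ring with center $w$ and radii $\rho_\pm$. Let $T_+$ be the union of the tiles with side in $(\rho_+/2,\rho_+]$ which meet $\{|t-w|\le2\rho_+\}$. Let $T_-$ be the union of the tiles with side in $(\rho_-/16,\rho_-/8]$ which meet $\{|t-w|\le\rho_-/4\}$; it is empty if $\rho_-=0$. We call a finite pole \textit{inner} if it lies in $T_-$, \textit{outer} if it lies outside $T_+$, and \textit{near} otherwise. Inner poles satisfy $|a_j-w|\le\rho_-/2$, and outer poles satisfy $|a_j-w|\ge2\rho_+$. Near poles lie in the enlargement of the ring, so there are at most $CL^3$ of them.

The \textit{type} of the curve consists of the following data:
\begin{itemize}
\item the number of real poles and the number of rings;
\item for each ring, the label of its center and the labels of its inner and outer poles;
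\item the assignment of the markings to the rings.
\end{itemize}
The sets $T_\pm$ consist of boundedly many tiles. By our numbering, the data of a ring are therefore determined by boundedly many integers between $0$ and $m$. Since $p\log m\le C$ and $m^{k}\le e^mk!$ for all $k$, the number of types is at most
\begin{equation}\label{eq-types}
m^{Cpm}\,(Cm)^{r+s}\le C^d\,(r+s)!.
\end{equation}

(3) \textit{Approximation.} Let $t$ be a marking assigned to a ring with center $w$. For an outer and an inner pole $a$, respectively, we use the identities
\begin{align*}
\frac1{t-a}&=-\sum_{\nu=0}^{D-1}\frac{(t-w)^\nu}{(a-w)^{\nu+1}}+\Big(\frac{t-w}{a-w}\Big)^D\frac1{t-a},\\
\frac1{t-a}&=\phantom{-}\sum_{\nu=0}^{D-1}\frac{(a-w)^\nu}{(t-w)^{\nu+1}}+\Big(\frac{a-w}{t-w}\Big)^D\frac1{t-a}.
\end{align*}
Inserting them into \eqref{eq-pf} gives
\begin{equation}\label{eq-approx}
f(t)=A_0+A_\infty t+\sum_{\text{near}}\frac{A_j}{t-a_j}+\sum_{\nu=0}^{D-1}\Big(b^+_\nu(t-w)^\nu+\frac{b^-_\nu}{(t-w)^{\nu+1}}\Big)+e(t),
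\end{equation}
where
$$b_\nu^+=-\sum_{\text{outer}}\frac{A_j}{(a_j-w)^{\nu+1}},\qquad b_\nu^-=\sum_{\text{inner}}A_j(a_j-w)^\nu.$$
The negative powers are omitted if there is no inner pole; otherwise $\rho_->0$ and $t\ne w$. By Lemma \ref{lem-frame}(b),
$$\|e(t)\|\le2^{-D}\sum_{a_j\ne\infty}\frac{\|A_j\|}{|t-a_j|}\le Cd^3\,2^{-D}.$$
For a marking at $\infty$ we have $f(\infty)=A_0$, without an error term.

For a fixed type, \eqref{eq-approx} is an identity of rational functions of $\xi$. Taking real and imaginary parts puts $G$ into the form required in Lemma \ref{lem-bezout}. The auxiliary functions are the real coordinates of the $b_\nu^\pm$, of which there are at most $8D$ for each ring. We can take
$$K=CL^3,\qquad H=CmD,\qquad J\le CDpm.$$
All denominators are products of factors $|z-z'|^2$, where $z,z'$ are distinct finite special points. We choose $C_2$ so large that $Cd^32^{-D}\le h/H$. This is possible with an absolute constant, because $\log(d^6/\varepsilon)\le6L$. Then $J\le Cm/L$ and $\log(H+1)\le CL$, so $(H+1)^J\le C^d$.

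(4) \textit{The mean over a cube.} Fix a coordinate cube of side $h$ in $\RR^{2n}$. For each type let $\Omega$ be the set of all $\xi$ with distinct special points, with errors at most $h/H$, and with $G(\xi)$ in the cube. Every curve that we count over a point of the cube gives a point of one of these sets, and the type and $\xi$ determine the curve. By the area formula, Lemma \ref{lem-bezout} and \eqref{eq-types}, the Euclidean mean over the cube of the number of our curves is at most
\begin{equation}\label{eq-cube}
C^d\,(r+s)!\,(CL^3)^{2n}\le(r+s)!\,(CL)^{18d}.
\end{equation}

(5) \textit{The mean over a box.} The point with affine coordinates $(X,Y)$ is represented by $v=(1+\gamma X,X,Y)$, and $\|v\|\ge1/(\gamma+1)$. In these coordinates the volume densities of $\RR\PP^2$ and $\CC\PP^2$ are constant multiples of $\|v\|^{-3}$ and $\|v\|^{-6}$. On a cube of side $h$ in $\RR^2$ or $\CC^2$ the vector $v$ varies by at most $Cd^2h\|v\|$. So, if $C_1$ is large, such a cube has Fubini--Study diameter at most $\varepsilon$, and the density varies on it by a factor of at most $2$.

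Now subdivide $\RR^{2n}$ into cubes of side $h$. Those which meet $B(\calP,\varepsilon)$ cover it up to a null set. They lie in the product of the balls of radius $2\varepsilon$, whose volume is at most $C^n$ times that of $B(\calP,\varepsilon)$. Hence passing from \eqref{eq-cube} to the mean over the box costs only a factor $C^n$.
\end{proof}

\subsection{A lower bound from a broccoli curve}\label{sub-lower}
To see that the factor $(r+s)!$ is needed, we lift a broccoli curve in the sense of \cite{GMS13,GS16}, all of whose vertices have Mikhalkin multiplicity $1$. It is a chain with ends attached, which winds repeatedly around the cycle of a smooth tropical cubic. In this way its markings stay in a bounded region as $d$ grows. No tropical result is used in the proof.

\begin{theorem}[Lower bound for the expected count]\label{thm-lower}
We have $\Ers\ge c^d\,(r+s)!$.
\end{theorem}

\begin{proof}
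(1) \textit{The curves.} Let $u_0,u_1,\ldots$ be the sequence of period $9$ which starts with
$$(1,0),\ (1,1),\ (1,2),\ (0,1),\ (-1,0),\ (-2,-1),\ (-1,-1),\ (0,-1),\ (1,-1).$$
These nine vectors have sum zero, and $\det(u_{k-1},u_k)=1$ for all $k$. Put $v_0=u_0$, $v_k=u_k-u_{k-1}$ for $0<k<n$, and $v_n=-u_{n-1}$. Since $n-1\equiv1\bmod3$, all $3d$ vectors $v_k$ belong to $\{(1,0),(0,1),(-1,-1)\}$. Their sum is zero, so each of the three occurs $d$ times. For $\beta\in\RR^2$ and real $\zeta_1<\cdots<\zeta_{n-1}$, the formula
\begin{equation}\label{eq-log}
\log f(e^\tau)=\beta+v_0\tau+\sum_{k=1}^{n-1}v_k\log(1+e^{\tau-\zeta_k}),\qquad|\im\tau|<\pi,
\end{equation}
therefore defines a real map $f:\PP^1\to\PP^2$ of degree $d$. Here the logarithm on the left is taken coordinatewise in $(\CC^*)^2\subset\PP^2$.

In this proof we list the complex markings first. They are $e^{\tau_i}$ with $\tau_i=\alpha_i+\sigma_i$, $\alpha_i=\zeta_{2i-1}$ and $\sigma_i\in\CC$, for $i\le s$. The real markings are $e^{\tau_i}$ with $\tau_i=\alpha_i\in\RR$, for $s<i\le r+s$. As a base point we take
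$$\zeta_k=k\Lambda,\qquad\sigma_i=\ii\pi/2\ \ (i\le s),\qquad\alpha_i=(s+i-\tfrac12)\Lambda\ \ (i>s),$$
where $\Lambda$ is a large constant. We keep $\alpha_1$ fixed. There is exactly one $\zeta_{k(i)}$ strictly between $\alpha_i$ and $\alpha_{i+1}$. As coordinates we use $\beta$, the $\sigma_i$, and the lengths $\ell_i=\zeta_{k(i)}-\alpha_i$ and $\ell_i'=\alpha_{i+1}-\zeta_{k(i)}$.

(2) \textit{Solving the point conditions.} Let $w_i$ be the value of \eqref{eq-log} at $\tau_i$, and consider the map
$$\Phi(\sigma,\ell,\ell')=\big((\im w_i)_{i\le s},\ (\re(w_{i+1}-w_i))_{i<r+s}\big)$$
between spaces of real dimension $2n-2$. It does not depend on $\beta$. We use maximum norms, and work in a ball of small constant radius $\rho$ around the base point.

Put $\Psi(\tau)=\beta+v_0\tau+\sum_{k=1}^{n-1}v_k\max(0,\tau-\zeta_k)$ for real $\tau$. Let $\Phi_0$ be defined like $\Phi$, but with $w_i$ replaced by
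$$w_i^0=\begin{cases}\Psi(\alpha_i)+u_{2i-2}\,\sigma_i+v_{2i-1}\log(1+e^{\sigma_i}),&i\le s,\\ \Psi(\alpha_i),&i>s.\end{cases}$$
The difference $w_i-w_i^0$ is a sum of terms $v_k\log(1+e^{\pm(\tau_i-\zeta_k)})$ over the $\zeta_k\ne\alpha_i$. For the $j$-th such $\zeta_k$ on either side of $\alpha_i$, the exponent has real part at most $-j\Lambda/3$ and is a signed sum of at most $Cj$ coordinates. Hence $\Phi-\Phi_0$ and its differential have norm at most $Ce^{-\Lambda/3}$, uniformly in $d$, $r$ and $s$.

We have $\Psi(\alpha_{i+1})-\Psi(\alpha_i)=u_{k(i)-1}\ell_i+u_{k(i)}\ell_i'$. So the differential of $\Phi_0$ at the base point is block triangular with respect to the two groups of variables $\sigma$ and $(\ell,\ell')$. Each of its two diagonal parts is a direct sum of $2\times2$ blocks. Their columns are
$$\big(\tfrac12v_{2i-1},\ u_{2i-2}+\tfrac12v_{2i-1}\big)\qquad\text{and}\qquad\big(u_{k(i)-1},\ u_{k(i)}\big),$$
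and their determinants are $-1/2$ and $1$. Each component of $\Phi_0$ depends on boundedly many coordinates, with bounded first and second derivatives independent of $\Lambda$. Thus the inverse of this differential has norm at most $C$, and $d\Phi_0$ varies by at most $C\rho$ on the ball.

Choose first $\rho$ small and then $\Lambda$ large. By the contraction principle, the image of $\Phi$ contains a ball of constant radius $\rho'>0$ around the value of $\Phi_0$ at the base point. Let $\mu_i$ be the value of $w_i^0$ at the base point, with $\beta$ chosen such that $\Psi(\alpha_1)=0$. Adjusting $\beta$, we can then prescribe all $w_i$ arbitrarily within $\rho'/2$ of $\mu_i$, with $w_i$ real for $i>s$.

(3) \textit{Counting.} The $\mu_i$ are bounded, since the slopes $u_k$ sum to zero over a period. Hence the configurations reached in (2) form a product set $V\subset\Crs$ which occupies a fraction at least $c^n$ of the volume. Each general configuration in $V$ lies on a real curve \eqref{eq-log} whose markings have strictly increasing moduli $|e^{\tau_i}|$.

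Apply this to all translates of $V$ under the group $S_r\times S_s$ permuting the points. A solution has at most $3d$ points over the coordinate lines. Once two of them are chosen as $0$ and $\infty$, the order of the moduli of its markings, and hence the permutation, is determined. So a solution is counted at most $9d^2$ times, and $\Ers\ge c^n\,r!\,s!/(9d^2)$. Finally, $r!\,s!\ge2^{-n}(r+s)!$.
\end{proof}

\begin{corollary}[Growth of the expected count]\label{cor-law}
Uniformly in $r$ and $s$, as $d\to\infty$,
$$\log\Ers=(r+s)\log d+O(d\log\log d).$$
The same formula holds for $\log\sup_\calP\Rrs(\calP,\varepsilon)$ if $\log(1/\varepsilon)$ is bounded by a fixed power of $\log d$. In particular $\log\Ers/\log N_d=1-s/n+o(1)$.
\end{corollary}

\begin{proof}
We have $\Ers\le\sup_\calP\Rrs(\calP,\varepsilon)$. Now combine Theorems \ref{thm-upper}, \ref{thm-lower} and \ref{thm-TW} with Stirling's formula, using $n/2\le r+s\le n$.
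\end{proof}

\section{Proof of non-reality for one conjugate pair}\label{sec-onepair}

The aim of this section is to show that the smoothed proportion of real curves tends to zero as soon as $s\ge1$. The idea is as follows. We single out $M$ of the markings, where $M$ is large but independent of $d$, and record their position in $\Mbar_{0,M}$. For a real solution this position is real with respect to a prescribed involution $\sigma\in S_M$. If the $M$ point conditions are instead independent complex random points, then by symmetry only few solutions can be close to having this property, since no involution is preferred to its conjugates. We compare the two situations by showing that the distribution of the solutions in $\Mbar_{0,M}$ hardly depends on the $M$ points.

For an involution $\sigma\in S_M$ let $Z_\sigma=\{x\in\Mbar_{0,M}:\bar x=\sigma x\}$.

\begin{lemma}[A test function for reality]\label{lem-test}
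Let $\theta>0$ and let $M$ be even and sufficiently large. If $\sigma\in S_M$ is a transposition or an involution without fixed points, then there is a smooth function $\varphi:\Mbar_{0,M}\to[0,1]$ which equals $1$ on $Z_\sigma$ and satisfies
$$\frac1{M!}\sum_{g\in S_M}\varphi(gx)\le\theta\qquad\text{for all }x.$$
\end{lemma}

\begin{proof}
We claim that the stabilizer in $S_M$ of any stable curve $x$ has order at most $M2^M$. Consider the automorphisms of the underlying curve which permute the markings and fix the first one. Root the dual tree at this marking, and specify such an automorphism component by component, moving away from the root. On a component with $\nu$ nodes and markings, the image of the component and of its point towards the root are already known. What remains is an affine map between two sets of $\nu-1\ge2$ points in $\CC$. A finite group of affine maps consists of rotations about one point, so there are at most $\nu-1\le2^{\nu-2}$ choices. The sum of $\nu-2$ over all components is $M-2$, which proves the claim.

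The involutions $\sigma'$ with $x\in Z_{\sigma'}$ lie in one coset of the stabilizer. So they make up a fraction at most $M2^M/(M-1)!!$ of the involutions without fixed points. If $q$ of them are transpositions with a common letter, then their pairwise products generate an alternating group of order $(q+1)!/2$ inside the stabilizer. This forces $q=o(M)$, so only $o(M^2)$ transpositions occur. In both cases, for large $M$, each $x$ lies in $Z_{\sigma'}$ for at most a fraction $\theta$ of the conjugates $\sigma'$ of $\sigma$.

The sets $Z_{\sigma'}$ are compact. Hence the last statement remains true for their $\delta$-neighborhoods in an $S_M$-invariant metric, if $\delta$ is small. Take $\varphi$ with support in the $\delta$-neighborhood of $Z_\sigma$, and use $gZ_\sigma=Z_{g\sigma g^{-1}}$.
\end{proof}

Let $4\le M\le n$. Choose $M$ of the markings, and fix a general $Q\in(\PP^2)^{n-M}$ as the conditions for the others. Let $U_Q=\{z\in(\PP^2)^M:(z,Q)\in U\}$. Choose a smooth projective compactification $\mathcal Y$ of $\ev^{-1}(U_Q\times\{Q\})$ on which the evaluation and forgetful maps extend to morphisms
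$$\pi:\mathcal Y\to(\PP^2)^M,\qquad\ft:\mathcal Y\to\Mbar_{0,M}.$$
The map $\pi$ is generically finite of degree $N_d$.

\begin{lemma}[Degree of a cross-ratio]\label{lem-cross}
Let $\ell\subset(\PP^2)^M$ be the product of a general line in one factor with general points in the other factors. The cross-ratio of any four of the $M$ markings has degree at most $CN_d/\sqrt d$ on the curve $\pi^{-1}(\ell)$.
\end{lemma}

\begin{proof}
The degree is the number of maps which send $n-1$ markings to general points and one marking to a general line, and for which the cross-ratio has a general value. By Kleiman transversality this is an intersection number on $\Mbar_{0,n}(\PP^2,d)$. We compute it by moving the cross-ratio to a boundary point of $\Mbar_{0,4}$, as in the proof of Kontsevich's formula \cite{FP97}.

The curve then splits into two components, each carrying two of the four markings. Neither component is contracted, since the conditions are pairwise disjoint. If the degrees are $d_1$ and $d_2$, the components must carry $3d_1-1$ and $3d_2-1$ of the point conditions. Their common node can be chosen in $d_1d_2$ ways. The marking on the line can be placed in $d_1$ ways on the first component and in $d_2$ ways on the second. So the degree equals
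$$\sum_{d_1+d_2=d}N_{d_1}N_{d_2}\,d_1^2d_2\binom{3d-5}{3d_1-2}\qquad\text{or}\qquad\sum_{d_1+d_2=d}N_{d_1}N_{d_2}\,d_1d_2d\binom{3d-6}{3d_1-3},$$
according to whether this marking is one of the four or not. With $\nu_k=N_k/(3k-1)!$, both sums are at most
$$CN_d\sum_{d_1+d_2=d}\frac{\nu_{d_1}\nu_{d_2}}{\nu_d}\,\frac{(d_1d_2)^3}{d^4}\le\frac{CN_d}{\sqrt d}\sum_{d_1+d_2=d}\frac1{\sqrt{d_1d_2}}\le\frac{CN_d}{\sqrt d},$$
where we have used Theorem \ref{thm-TW}.
\end{proof}

Let $\omega_i$ be the Fubini--Study form of the $i$-th factor of $(\PP^2)^M$, with area $1$ on lines, and put $\omega_0=\omega_1+\cdots+\omega_M$. We normalize $dd^c$ such that $\omega_i=dd^c\log\|(1,z_i)\|$ in a unitary affine chart. An integrable function $v$ with $dd^cv\ge-\omega_0$ is called \textit{$\omega_0$-plurisubharmonic}; we always use the representative which is locally the sum of a plurisubharmonic and a smooth function. Such functions satisfy
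\begin{equation}\label{eq-sup}
\sup v\le C_M+\text{the mean of $v$ over $(\PP^2)^M$},
\end{equation}
by the standard compactness property of this class, see \cite{GZ05}. The next lemma is an inequality of Remez type; compare \cite{Bru99}.

\begin{lemma}[Means over real boxes]\label{lem-psh}
Let $M=r'+2s'$ and let $B\subset\mathcal C_{(r',s')}\subset(\PP^2)^M$ be a box of radius $\varepsilon\le1$. If $v$ is $\omega_0$-plurisubharmonic with mean $0$ over $(\PP^2)^M$, then its mean over $B$ is at least $-C_M\log(2/\varepsilon)$.
\end{lemma}

\begin{proof}
Use unitary affine charts centered at the points of the center of $B$, taking real charts at the real points and conjugate charts $z,z'$ at each pair. Replace $z,z'$ by $(z+z')/2$ and $(z-z')/(2\ii)$. In the resulting coordinates $x\in\CC^{2M}$, the real configurations form $\RR^{2M}$. The box lies in the cube $[-2\varepsilon,2\varepsilon]^{2M}$, and its normalized volume is at most $C_M$ times the normalized Lebesgue measure of this cube. Since $v\le C_M$, it is enough to bound from below the mean over the cube of the plurisubharmonic function
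$$\tilde v=v+\sum_i\log\|(1,z_i)\|\le M\log^+\|x\|+C_M.$$

Let first $g\not\equiv-\infty$ be subharmonic on $\CC$ with $g\le M\log^+|x|+O(1)$, and let $g_0$ be its mean over the unit circle. By the Riesz representation,
$$g(x)=g_0+\int\big(\log|x-w|-\log^+|w|\big)\,d\mu(w)$$
for a positive measure $\mu$ of mass at most $M$. For every $w$, the mean of the integrand over $x\in[-2\varepsilon,2\varepsilon]$ is at least $-C\log(2/\varepsilon)$. So the mean of $g$ over this interval is at least $g_0-CM\log(2/\varepsilon)$.

Averaging $\tilde v$ over intervals or circles in all variables but one gives a subharmonic function with this growth. We can thus exchange circles for intervals one variable at a time. It follows that the mean of $\tilde v$ over the cube is at least its mean over the unit torus minus $C_M\log(2/\varepsilon)$. The mean over the torus is at least the mean over the unit polydisc. The latter is at least $-C_M$, because \eqref{eq-sup} and the vanishing of the mean of $v$ bound its $L^1$-norm.
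\end{proof}

\begin{theorem}[Non-reality for one conjugate pair]\label{thm-onepair}
For every $\theta>0$ there is a constant $C_\theta$ such that
$$\frac{\Rrs(\calP,\varepsilon)}{N_d}\le\theta+C_\theta\,\frac{\log(2/\varepsilon)}{\sqrt d}$$
for all $d$, all $s\ge1$, all $\calP\in\Crs$ and all $0<\varepsilon\le1$. In particular, the left hand side tends to $0$ as $d\to\infty$, uniformly in $s\ge1$ and $\calP$, provided $\log(1/\varepsilon)=o(\sqrt d)$.
\end{theorem}

\begin{proof}
Choose $M$ as in Lemma \ref{lem-test}. By increasing $C_\theta$ we may assume $n\ge2M$. Then $r\ge M-2$ or $2s\ge M$. In the first case we single out one conjugate pair and $M-2$ real markings. Otherwise we single out $M/2$ conjugate pairs. Conjugation permutes these $M$ markings by a transposition, respectively by an involution without fixed points. Call it $\sigma$, and let $\varphi$ be the corresponding test function.

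The box $B(\calP,\varepsilon)$ is the product of a box $B$ for these markings and a box for the others. Almost every point $Q$ of the second box is general, because real configurations are Zariski dense. By Fubini's theorem it is enough to fix such a $Q$ and to estimate the mean over $B$. For $z\in U_Q$ put
$$u(z)=\frac1{N_d}\sum_{y\in\pi^{-1}(z)}\varphi(\ft(y)).$$
This function is bounded and smooth on $U_Q$. It has the following two properties.
\begin{itemize}
\item[(A)] For $z\in B\cap U_Q$ we have $\Rrs(z,Q)\le N_d\,u(z)$, since $\ft$ sends real solutions to $Z_\sigma$.
\item[(B)] The mean of $u$ over $(\PP^2)^M$ is at most $\theta$. Indeed, permuting the factors preserves the volume and only relabels the solutions. So the mean does not change when $\varphi$ is replaced by its average over $S_M$.
\end{itemize}

The cross-ratios of all quadruples embed $\Mbar_{0,M}$ into a product of projective lines \cite[Appendix D]{MS12}. Hence the sum of the pullbacks of the Fubini--Study form under these maps is a K\"ahler form. Let $\omega$ be a multiple of it, depending only on $\varphi$, such that $dd^c\varphi\ge-\omega$. Then
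$$T=\frac1{N_d}\,\pi_*\ft^*\omega$$
is a closed positive $(1,1)$-current on $(\PP^2)^M$ which is smooth on $U_Q$. Since $\pi_*$ commutes with $dd^c$ and preserves positivity, we have $dd^cu\ge-T$ as currents on all of $(\PP^2)^M$.

The class of $T$ is $\sum_i\kappa_i[\omega_i]$, where $\kappa_i=N_d^{-1}\int_{\pi^{-1}(\ell)}\ft^*\omega$ for a general line $\ell$ in the $i$-th factor. By Lemma \ref{lem-cross}, we have $0\le\kappa_i\le\kappa$ with $\kappa=C_\theta/\sqrt d$. Write
$$T=\sum_i\kappa_i\omega_i+dd^cv,$$
where $v$ has mean $0$. Then $dd^cv\ge-\kappa\omega_0$ and $dd^c(u+v)\ge-\kappa\omega_0$. So $v/\kappa$ and $(u+v)/\kappa$ are $\omega_0$-plurisubharmonic. Both are smooth on $U_Q$, so no choice of representative is involved there. By \eqref{eq-sup} and (B),
$$u\le\theta+C_M\kappa-v\qquad\text{on }U_Q.$$
By Lemma \ref{lem-psh}, the mean of $-v$ over $B$ is at most $C_M\kappa\log(2/\varepsilon)$. As $B\setminus U_Q$ is a null set, the theorem follows from (A).
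\end{proof}

\begin{corollary}[Totally real chambers are thin]\label{cor-thin}
Let $s\ge1$. Suppose that at least half of the $N_d$ solutions are real for every configuration in general position in a box of radius $\varepsilon$. Then $\varepsilon\le2e^{-c\sqrt d}$.
\end{corollary}

\begin{proof}
Take $\theta=1/4$ in Theorem \ref{thm-onepair}.
\end{proof}

\begin{remark}[Only boundedly many points have to move]
The proof of Theorem \ref{thm-onepair} perturbs only $M$ of the points, where $M$ depends on $\theta$ alone. The other $n-M$ points merely have to avoid a proper algebraic subset, and the estimate is uniform in their position. They may, for instance, be arbitrarily close to a tropical limit or to a fixed curve.
\end{remark}

\begin{remark}[Individual configurations]
It is natural to ask whether $\Rrs(\calP)\le C^d(r+s)!$ holds for every $\calP$ in general position. This would prove non-maximality when $s$ is proportional to $d$ and $d$ is large. Our arguments do not give it. In Theorem \ref{thm-upper} the number $D$ of Laurent coefficients tends to infinity as $\varepsilon\to0$, and in Theorem \ref{thm-onepair} the potential $v$ need not be bounded from below. So a counterexample, if it exists, is not ruled out on very small chambers.
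\end{remark}

\begin{remark}[Totally real configurations]
For $s=0$ the involution $\sigma$ in Section \ref{sec-onepair} is the identity. Then $Z_\sigma$ is invariant under $S_M$, and no test function as in Lemma \ref{lem-test} exists. Theorem \ref{thm-upper} is also weaker than the trivial bound in this case, as \cite{IKS04} leaves no room for a gain on the logarithmic scale. Whether all $N_d$ rational curves through $3d-1$ real points can be real in large degree is therefore not decided here.
\end{remark}

\end{document}
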